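\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\n}{\mathbb{N}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}

\title[Joinings of von Neumann flows]{On joinings of von Neumann flows over arbitrary interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
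\subjclass[2020]{37A10, 37A35, 37E05, 37E35}

\begin{abstract}
We describe the joinings of special flows built over an arbitrary ergodic interval exchange transformation and under a piecewise absolutely continuous roof function with non-zero sum of jumps. No Diophantine condition is assumed. Every such flow is a finite extension of a flow with minimal self-joinings, and the degree is bounded in terms of the number of intervals. Two such flows are disjoint unless these canonical factors are isomorphic. Rescalings with different absolute speeds are always disjoint. For almost every interval exchange the flow is disjoint from its inverse, and it has minimal self-joinings if the roof is continuous on the exchanged intervals.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In \cite{vN} von Neumann produced flows with continuous spectrum by taking special flows over irrational rotations under piecewise smooth functions with non-zero sum of jumps. These flows have remained a basic test for the isomorphism problem. One would like to know when two of them are isomorphic, whether such a flow can be isomorphic to its inverse or to a rescaling of itself, and what its factors are. All these are questions about joinings, and the model for an answer is Ratner's work \cite{Rat} on horocycle flows.

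Let $T$ be an interval exchange transformation (IET) of $I=[0,1)$ which is ergodic for the Lebesgue measure, and let $f:I\to\re$ satisfy $\inf f>0$. Suppose that $I$ is divided into $d$ intervals, on each of which $T$ is a translation and $f$ is absolutely continuous. If the sum of jumps
\[
S(f):=\int_0^1Df(x)\,dx
\]
is not zero, we call the special flow $T^f$ a \emph{von Neumann flow} with $d$ intervals. The partition may be finer than the one defining $T$, so the discontinuities of $f$ can be located anywhere. Recall that a flow has \emph{minimal self-joinings} if its only ergodic self-joinings are the product measure and the graphs of its own time maps.

Most of what is known concerns rotations. For bounded partial quotients, Fr\k{a}czek and Lema\'nczyk \cite{FL06} proved a version of Ratner's property and deduced that non-product ergodic joinings are finite extensions. Examples with minimal self-joinings over such rotations were found in \cite{FL09a}; see also \cite{Zh} for recent work on this property for special flows. Non-isomorphism and disjointness results for roofs with one discontinuity are due to Kanigowski and Solomko \cite{KS2} and to Dong and Kanigowski \cite{DK}. Non-reversibility was studied in \cite{FKL}.

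Our starting point is the paper \cite{BF} of Berk and Fr\k{a}czek. They proved that, for almost every IET, a von Neumann flow whose roof is absolutely continuous on the exchanged intervals is not isomorphic to its inverse. Their criterion was upgraded to a criterion for disjointness in \cite{BFR}. Berk and Kanigowski \cite{BK} proved disjointness of rational rescalings for almost every IET and piecewise linear roofs; see \cite{BU} for a recent account of this problem. These results exploit renormalization times available for typical IETs, and they do not classify joinings.

The aim of this paper is to describe the joinings of \emph{all} von Neumann flows. Ratner's method follows two nearby orbits until they have drifted apart by a definite amount. Over an IET, a discontinuity may separate the orbits before any drift is visible. The known remedy (see \cite{KKU} for logarithmic roofs) requires a Diophantine condition. We do not prove any form of Ratner's property. Instead we compare two points which may be far apart, but lie in one Rokhlin tower that closes up in two independent ways. The main result is the following.

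\begin{theorem}\label{thm:main}
Every von Neumann flow $T^f$ with $d$ intervals is weakly mixing and is an $N$-to-one extension, with $N\le 8(d+2)^6$, of a flow with minimal self-joinings. We call this factor the \emph{core} of $T^f$. It has the following properties.
\begin{enumerate}[(i)]
\item Up to a time shift of one coordinate, every non-product ergodic self-joining of $T^f$ is an ergodic component of the relatively independent joining over the core. There are at most $N$ such components.
\item Every non-trivial factor of $T^f$ contains the core.
\item Every non-product ergodic joining of $T^f$ with an ergodic flow $Y$ is a finite extension of $Y$. Such a joining exists if and only if some symmetric power of the core is a factor of $Y$.
\item Two von Neumann flows, over possibly different IETs, are disjoint if and only if their cores are not isomorphic. Every non-product ergodic joining between them projects onto the graph of an isomorphism of the cores.
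\end{enumerate}
\end{theorem}

In particular every von Neumann flow is mildly mixing, has finitely many factors and has finite index in its centralizer. For the problems of self-similarity and reversibility we obtain two further results.

\begin{theorem}\label{thm:resc}
Let $(\ph_t)$ be any von Neumann flow.
\begin{enumerate}[(i)]
\item If $c,c'\in\re\setminus\{0\}$ and $|c|\ne|c'|$, then $(\ph_{ct})$ and $(\ph_{c't})$ are disjoint.
\item Either $(\ph_t)$ is disjoint from its inverse, or its core is conjugate to its inverse by an involution. Both cases occur.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:typ}
Let $\pi$ be an irreducible permutation of at least two symbols. For almost every length vector $\la$, the IET $T=T_{\pi,\la}$ has the following properties.
\begin{enumerate}[(i)]
\item Every von Neumann flow over $T$ is disjoint from its inverse.
\item Every von Neumann flow over $T$ whose roof is absolutely continuous on the exchanged intervals has minimal self-joinings.
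\end{enumerate}
Statement (i) also holds for every irrational rotation.
\end{theorem}

The core can be a proper factor. For a rotation and $f(x)=1+\{kx\}$ we have $d=k+1$, and the translations by multiples of $1/k$ commute with the flow, so $N\ge d-1$. We do not know the optimal bound for $N$. Nor do we give a criterion, in terms of the IETs and the roofs, for two cores to be isomorphic. The case $S(f)=0$, which includes translation flows, is of a different nature (compare \cite{CE}) and is not considered here.

Section~\ref{sec:prel} contains background on special flows and joinings. In Section~\ref{sec:lim} we show that weak limits of off-diagonal joinings at infinity are Lipschitz, in total variation, under time shifts of one coordinate. This refines the absence of partial rigidity, proved for rotations in \cite{FL06}.

In Section~\ref{sec:crit} we introduce towers with two independent returns, which we call frames. The central statement, Theorem~\ref{thm:key}, says that an ergodic self-joining which keeps putting both points into such a tower is the product measure or is off-diagonal. The proof uses Ratner's extra invariance argument, and a comparison with averages of off-diagonal joinings of the kind familiar from rank one systems (see e.g.\ \cite{CE}).

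In Section~\ref{sec:iets} we construct frames of definite area for every ergodic IET, starting from Katok's double induction \cite{Ka}. In Section~\ref{sec:main} a counting argument gives Theorem~\ref{thm:main}. This step is in the spirit of King's work \cite{Ki} on mixing maps of finite rank and of del Junco and Rudolph \cite{dJR}, although von Neumann flows are never mixing and need not have finite rank \cite{KS1}. Theorems~\ref{thm:resc} and~\ref{thm:typ} are proved in Sections~\ref{sec:resc} and~\ref{sec:typ}.

\section{Preliminaries}\label{sec:prel}

\subsection{Special flows}
Fix a von Neumann flow $T^f=(\ph_t)_{t\in\re}$ with $d$ intervals. Let $D$ be the set of the $d+1$ endpoints of these intervals, and put $S=S(f)$ and $m=\int_If$. The flow acts on
\[
X=\{(x,r):x\in I,\ 0\le r<f(x)\}
\]
and preserves the normalized area $\mu$. We write points of $X$ as $z=(x,r)$ and $w=(y,r')$. Let $f^{(k)}$, $k\in\z$, be the Birkhoff cocycle of $f$. For any real $r$ put $[x,r]=\ph_r(x,0)$. Then
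\begin{gather}
[x,r]=[T^kx,\ r-f^{(k)}(x)],\label{eq:glue}\\
f^{(q)}(T^kx)-f^{(q)}(x)=f^{(k)}(T^qx)-f^{(k)}(x).\label{eq:comm}
\end{gather}
If $\ph_sz$ lies above $T^kx$, then $k/s\to1/m$ in measure as $|s|\to\infty$, by the ergodic theorem.

The \emph{horizontal shift} is $H_v(x,r)=[x+v,r]$ if $x+v\in I$, and $H_vz=z$ otherwise. It is injective and measure-preserving on the set where $(x+v,r)\in X$. The measure of this set tends to $1$ as $v\to0$.

An open interval $U\subset I$ is \emph{$k$-free} if $T^iU\cap D=\emptyset$ for $0\le i<k$. In that case $T^i$ is a translation on $U$ for $0\le i\le k$, and $f^{(k)}$ is absolutely continuous on $U$ with derivative $(Df)^{(k)}$. If in addition the intervals $T^iU$, $0\le i<k$, are disjoint, we say that $U$ is the \emph{base of a tower of height $k$}. A point whose first $k$ iterates stay further than $|v|$ from $D$ lies in a $k$-free interval together with its translate by $v$. Hence for $k\ge1$
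\begin{equation}\label{eq:split}
\Leb\{x:\ x,\,x+v\text{ do not lie in a common $k$-free interval}\}\le2(d+1)k|v|.
\end{equation}

\begin{remark}\label{rem:almost}
If $\Leb(W_n\triangle TW_n)\to0$, then $\mu\{z:x\in W_n\}-\Leb(W_n)\to0$. Indeed, every weak $L^2$-limit of the indicators of $W_n$ is $T$-invariant, hence constant.
\end{remark}

We will use a topology in which the flow is continuous. Let $(B_j)$ be a sequence of Lipschitz functions, compactly supported in the open set $\{x\notin D,\ 0<r<f(x)\}$, which separates its points. The map $z\mapsto(t\mapsto B_j(\ph_tz))_j$ sends $X$ into $C(\re)^{\n}$. It is injective on a set of full measure and conjugates the flow to the shift. Its image is relatively compact by the Arzel\`a--Ascoli theorem. We identify $X$ with the closure of this image, so that $(\ph_t)$ is a continuous flow on a compact metric space. If the $T$-orbit of $x$ avoids $D$, then $H_vz\to z$ as $v\to0$, by \eqref{eq:glue}. Thus
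\begin{equation}\label{eq:cont}
\sup_{|v|\le\ell}\operatorname{dist}(H_vz,z)\to0\quad\text{in measure as }\ell\to0.
\end{equation}

\subsection{Joinings}
We refer to \cite{Gl} for general facts. The ergodic components of a joining of ergodic flows are joinings. The \emph{off-diagonal} joining $\mu_s$ is the law of $(z,\ph_sz)$. It is ergodic and is carried by
\[
\Orb=\{(z,\ph_sz):z\in X,\ s\in\re\}.
\]
Conversely, an ergodic self-joining which charges $\Orb$ is off-diagonal, since $s$ is an invariant function on $\Orb$.

For a measure $\rho$ on $X\times X$ we write $\rho^\tau=(\mathrm{Id}\times\ph_\tau)_*\rho$. If $\rho$ has marginals $\mu$, the flow is weakly mixing and $\rho^\tau=\rho$ for some $\tau\ne0$, then $\rho=\mu\otimes\mu$. This holds because $\ph_\tau$ is ergodic, hence disjoint from the identity.

Let $\rho=\int\rho_y\otimes\de_y\,d\nu(y)$ be a joining of a flow on $X$ with a flow on $(Y,\nu)$. We denote its relative square by
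\[
\widehat\rho=\int\rho_y\otimes\rho_y\,d\nu(y).
\]
It is a self-joining of the flow on $X$. We say that $\rho$ is \emph{finite over $Y$} if it is carried by a Borel set whose sections over $Y$ are finite. We call it \emph{finite} if it is finite over both coordinates. Ergodic components and compositions of finite joinings are finite. The product of non-atomic measures is not finite.

\begin{lemma}\label{lem:atoms}
Let $\rho$ be an ergodic joining of an aperiodic flow on $X$ with a flow on $Y$. If $\gamma=\widehat\rho(\Orb)>0$, then $k=1/\gamma$ is an integer, and almost every $\rho_y$ is uniformly distributed on $k$ points lying on distinct orbits.
\end{lemma}

\begin{proof}
The $\rho_y$-measure of the orbit of $z$ is an invariant function of $(z,y)$ with integral $\gamma$. So it equals $\gamma$ almost everywhere, and $\rho_y$ is carried by $1/\gamma$ orbits. Parametrize the orbit of $z$ by $t\mapsto\ph_tz$, and let $M(z,y)$ be the least median of the restriction of $\rho_y$ to it. The function $M$ is invariant, hence constant $\rho$-almost everywhere. Since $M(\ph_tz,y)=M(z,y)-t$, the restriction is a single atom.
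\end{proof}

We will quote two results.

\begin{theorem}[Ryzhikov, see \cite{Ry,RT}]\label{thm:pid}
If a weakly mixing flow has minimal self-joinings, then each of its pairwise independent self-joinings, of any order, is the product measure.
\end{theorem}

\begin{theorem}[see \cite{FL05}]\label{thm:nomix}
A special flow over an ergodic IET, under a roof of bounded variation which is bounded away from zero, is disjoint from all mixing flows.
\end{theorem}

\section{Limit theorem for off-diagonal joinings}\label{sec:lim}

We begin with a uniform description of the drift between nearby orbits.

\begin{lemma}\label{lem:shear}
There are sets $Y_n\subset I$ with $\Leb(Y_n)\to1$ and numbers $\ep_n\to0$ such that
\[
\big|f^{(k)}(x+v)-f^{(k)}(x)-kvS\big|\le\ep_n\,n|v|
\]
whenever $x\in Y_n$, $0\le k\le n$, and $x$, $x+v$ lie in a common $k$-free interval.
\end{lemma}

\begin{proof}
Let $g_n=n^{-1}\max_{0\le k\le n}|(Df)^{(k)}-kS|$. By Birkhoff's theorem $g_n\to0$ almost everywhere. Moreover $g_n\le n^{-1}|Df|^{(n)}+|S|$, and the right-hand side converges in $L^1$. Hence $\|g_n\|_1\to0$. Put $\ep_n=\|g_n\|_1^{1/2}+1/n$, and let $Y_n$ be the set where the uncentred Hardy--Littlewood maximal function of $g_n$ is at most $\ep_n$. The weak type inequality gives $\Leb(Y_n)\to1$. The quantity to be estimated is at most $n\,|\int_x^{x+v}g_n|$.
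\end{proof}

\begin{theorem}\label{thm:lip}
There is $C>0$ with the following property. Let $P_n$ be probability measures on $\re$ such that $P_n([-M,M])\to0$ for every $M$, and suppose that $\int\mu_s\,dP_n(s)\to J$. Then
\[
|J^\tau(A)-J(A)|\le C|\tau|\qquad\text{for all $\tau\in\re$ and all Borel sets }A\subset X\times X.
\]
\end{theorem}

\begin{proof}
Since $\mu_s^\tau=\mu_{s+\tau}$, it is enough to show that for every continuous $\Phi:X\times X\to[0,1]$
\begin{equation}\label{eq:lip}
\limsup_{|s|\to\infty}\Big|\int\Phi\,d\mu_{s+\tau}-\int\Phi\,d\mu_s\Big|\le C|\tau|.
\end{equation}
Exchanging the coordinates turns $\mu_s$ into $\mu_{-s}$, so we may assume that $s\to+\infty$. Put
\[
v=-\frac{\tau m}{sS},\qquad n=\lceil 2s/m\rceil,
\]
and write $\ph_sz=(T^kx,\tilde r)\in X$. Outside a set of measure $o(1)$ we have $0\le k\le n$, $kvS=-\tau+o(1)$ and $x\in Y_n$. The roof is bounded and $n|v|\to2|\tau|/|S|$. So, by \eqref{eq:split}, outside a further set of $\mu$-measure at most $C|\tau|+o(1)$ the points $x$ and $x+v$ lie in a common $n$-free interval. Here $C$ depends only on the flow. For the remaining points, \eqref{eq:glue} and Lemma~\ref{lem:shear} give
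\[
\ph_sH_vz=\big[T^kx+v,\ \tilde r-f^{(k)}(x+v)+f^{(k)}(x)\big]=\ph_{\tau+o(1)}H_v\ph_sz.
\]
On the other hand,
\[
\int\Phi\,d\mu_s=\int\Phi(H_vz,\ph_sH_vz)\,d\mu(z)+o(1).
\]
Applying \eqref{eq:cont} to $z$ and to $\ph_sz$, we obtain \eqref{eq:lip}.
\end{proof}

\begin{corollary}\label{cor:wm}
The flow $T^f$ is weakly mixing.
\end{corollary}

\begin{proof}
The flow is ergodic. Suppose that $e$ is an eigenfunction of modulus one with frequency $\xi\ne0$. Let $J$ be a limit point of $\mu_{2\pi n/\xi}$, $n\to\infty$. As all these measures have the same marginals, $\int e(z)\overline{e(w)}\,dJ=1$. So $A=\{e(z)=e(w)\}$ satisfies $J(A)=1$, whereas $J^\tau(A)=0$ for small $\tau\ne0$. This contradicts Theorem~\ref{thm:lip}.
\end{proof}

\begin{corollary}\label{cor:dom}
Let $P_n$ be measures on $\re$ with bounded total masses such that $\int\mu_s\,dP_n(s)\to J$. Let $\rho$ be an ergodic self-joining. If some non-zero measure $\tilde\rho$ satisfies $\tilde\rho\le\rho$ and $\tilde\rho\le J$, then $\rho$ is the product measure or is off-diagonal.
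\end{corollary}

\begin{proof}
Pass to a subsequence along which $P_n$ converges vaguely to some $P$. Then
\[
J=\int\mu_s\,dP(s)+bJ',
\]
where $b\ge0$ and $J'$ is a limit as in Theorem~\ref{thm:lip}. Let $G$ be the set of points generic for $\rho$. Then $J(G)\ge\tilde\rho(G)>0$.

Suppose that $\rho$ is neither the product measure nor off-diagonal. Then $\mu_s(G)=0$ for all $s$, so $J'(G)>0$. The set $G_\tau=(\mathrm{Id}\times\ph_\tau)G$ consists of points generic for $\rho^\tau$. The measures $\rho^\tau$ are pairwise distinct by Corollary~\ref{cor:wm}, so the sets $G_\tau$ are pairwise disjoint. But $J'(G_\tau)\ge J'(G)-C|\tau|>0$ for all small $\tau$, which is impossible for a finite measure.
\end{proof}

\section{A criterion for self-joinings}\label{sec:crit}

If both coordinates of a non-product ergodic joining return close to themselves, their return times cannot differ by a bounded non-zero amount. We state this also for joinings with the inverse flow.

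\begin{lemma}\label{lem:return}
Let $\iota=\pm1$, and let $\rho$ be a non-product ergodic joining of $(\ph_t)$ and $(\ph_{\iota t})$. Let $q_n\in\n$ and $\eta_n\to0$, and let $E_n\subset X\times X$ be sets on which
\[
T^{q_n}x=x+\eta_n,\qquad T^{\iota q_n}y=y+\iota\eta_n.
\]
Put $\Theta_n=\iota f^{(q_n)}(x)-f^{(\iota q_n)}(y)$. Then for all $0<\ep<M$
\[
\rho\big(E_n\cap\{\ep\le|\Theta_n|\le M\}\big)\to0.
\]
\end{lemma}

\begin{proof}
Define $R_n(z,w)=(\ph_tz,\ph_{\iota t}w)$ with $t=f^{(q_n)}(x)$. The joint flow is a special flow over the section $\{r=0\}$, and $\rho$ is the product of $dr$ and a measure invariant under the Poincar\'e map of this section. On the set $\{r<f(T^{q_n}x)\}$, the map $R_n$ applies the $q_n$-th power of the Poincar\'e map and keeps $r$. So it is injective and preserves $\rho$ there. This set contains $E_n$ up to measure $o(1)$. By \eqref{eq:glue},
\begin{equation}\label{eq:R}
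R_n(z,w)=(H_{\eta_n}z,\ \ph_{\Theta_n}H_{\iota\eta_n}w)\qquad\text{on }E_n.
\end{equation}

Suppose that the conclusion fails. Along a subsequence, the joint law of $(z,w,\Theta_n)$ on $E_n\cap\{\ep\le|\Theta_n|\le M\}$ converges to a non-zero measure $\omega$ on $X\times X\times\{\ep\le|\theta|\le M\}$. The image of $\omega$ under $(z,w,\theta)\mapsto(z,w)$ is at most $\rho$. By \eqref{eq:R} and \eqref{eq:cont}, so is its image under $(z,w,\theta)\mapsto(z,\ph_\theta w)$. Hence there is a triple with $\theta\ne0$ for which both $(z,w)$ and $(z,\ph_\theta w)$ are generic for $\rho$. The second pair is also generic for $\rho^\theta$. Thus $\rho^\theta=\rho$, and $\rho$ is the product measure, a contradiction.
\end{proof}

\begin{definition}\label{def:frame}
A \emph{frame} consists of an open interval $U$, positive integers $h,q_1,q_2$ and real numbers $\eta_1,\eta_2$ such that, for $j=1,2$:
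\begin{enumerate}[(a)]
\item $U$ is the base of a tower of height $h$;
\item $U$ is $q_j$-free and $T^{q_j}u=u+\eta_j$ for $u\in U$;
\item the convex hull of $U\cup(U+\eta_j)$ is $h$-free.
\end{enumerate}
Its \emph{box} is the set $Q=\{(x,r)\in X:x\in\bigcup_{0\le i<h}T^iU\}$.

A sequence of frames is \emph{regular of area $a>0$} if along it $h\to\infty$, $h|U|\to a$, the numbers $q_j/h$ and $h|\eta_j|$ are bounded, and $|q_1\eta_2-q_2\eta_1|$ is bounded away from zero.
\end{definition}

By Remark~\ref{rem:almost}, the boxes $Q_n$ of a regular sequence satisfy $\mu(Q_n)\to a$.

\begin{theorem}\label{thm:key}
Let $Q_n$ be the boxes of a regular sequence of frames. If an ergodic self-joining $\rho$ of $T^f$ is neither the product measure nor off-diagonal, then $\rho(Q_n\times Q_n)\to0$.
\end{theorem}

\begin{proof}
Suppose, after passing to a subsequence, that $\rho(Q_n\times Q_n)$ is bounded away from zero. We suppress the index $n$. For $(z,w)\in Q\times Q$ write
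\[
x=T^iu,\qquad y=T^{i'}u',\qquad u,u'\in U,\quad 0\le i,i'<h,
\]
and put $\de=u'-u$ and $k=i'-i$. Then $T^kx=y-\de$, $|\de|\le1/h$ and $|k|<h$.

\smallskip
\textbf{Step 1.} We show that $h\de\to0$ and $k/h\to0$ in probability on $Q\times Q$.

By (b) and (c), $U$ is $(q_j+h)$-free, and $T^{q_j}x=x+\eta_j$, $T^{q_j}y=y+\eta_j$. Suppose first that $k\ge0$. By \eqref{eq:comm},
\[
f^{(q_j)}(y)-f^{(q_j)}(x)=\big[f^{(q_j)}(y)-f^{(q_j)}(y-\de)\big]+\big[f^{(k)}(x+\eta_j)-f^{(k)}(x)\big].
\]
The points $y$ and $y-\de$ lie in the $q_j$-free interval $T^{i'}U$. The points $x$ and $x+\eta_j$ lie in the $i$-th image of the convex hull in (c), which is $k$-free because $i+k<h$. Apply Lemma~\ref{lem:shear}, with the parameter $\max(h,q_1,q_2)=O(h)$, at $y$ and at $x$. Outside a set of $\rho$-measure $o(1)$ we get
\begin{equation}\label{eq:det}
f^{(q_j)}(y)-f^{(q_j)}(x)=S\,(q_j\de+k\eta_j)+o(1).
\end{equation}
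For $k<0$ the same formula follows by exchanging the roles of $x$ and $y$.

The right-hand side of \eqref{eq:det} is bounded. By Lemma~\ref{lem:return} and $S\ne0$, both numbers $A_j=q_j\de+k\eta_j$ tend to zero in probability on $Q\times Q$. Since
\[
(q_1\eta_2-q_2\eta_1)\,\de=\eta_2A_1-\eta_1A_2,\qquad
(q_1\eta_2-q_2\eta_1)\,k=q_1A_2-q_2A_1,
\]
the claim follows from regularity.

\smallskip
\textbf{Step 2.} We approximate $(z,w)$ by a family of pairs lying on a common orbit.

Let $b=f^{(i)}(u)+r$ and $b'=f^{(i')}(u')+r'$, so that $z=[u,b]$ and $w=[u',b']$. Put $s=b'-b$. Then
\begin{equation}\label{eq:s}
s=f^{(k)}(x)+\big[f^{(i')}(u')-f^{(i')}(u)\big]+r'-r.
\end{equation}
The levels of the tower are disjoint, so the bracket is at most $\|Df\|_1$ in absolute value. Hence $s=f^{(k)}(x)+O(1)$. By Step 1 there are numbers $\ep_n'\to0$ such that the set
\[
\Omega=\{(z,w)\in Q\times Q:\ h|\de|\le\ep_n',\ |s|\le\ep_n'h\}
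\]
has $\rho$-measure bounded away from zero. Since $\inf f>0$, we have $k=o(h)$ uniformly on $\Omega$.

For $(z,w)\in\Omega$ and $\tilde u\in U$ put $\tilde z=H_{\tilde u-u}z=[T^i\tilde u,r]$. By \eqref{eq:glue} and \eqref{eq:s},
\[
\ph_s\tilde z=\big[T^{i'}\tilde u,\ r+s-f^{(k)}(T^i\tilde u)\big]=\ph_\theta H_{\tilde u-u'}w,
\]
where
\[
\theta=\big[f^{(i')}(u')-f^{(i')}(u)\big]-\big[f^{(k)}(T^i\tilde u)-f^{(k)}(T^iu)\big].
\]
Up to sign, each bracket is the integral of $Df$ over a union of disjoint intervals. The total lengths of these unions are at most $h|\de|$ and $|k||U|$, and both tend to zero uniformly. As $Df$ is integrable, $\theta\to0$ uniformly.

Now choose $\tilde u$ uniformly in $U$, independently of $(z,w)$. By \eqref{eq:cont}, the distance between $(\tilde z,\ph_s\tilde z)$ and $(z,w)$ tends to zero in probability on $\Omega$. We discard the event $r\ge f(T^i\tilde u)$. Its probability is $o(1)$, because $f$ is uniformly continuous on each of the $d$ intervals. On the remaining part of $\Omega\times U$, the laws of the two pairs converge along a subsequence to the same measure $\tilde\rho$. It is non-zero and satisfies $\tilde\rho\le\rho$.

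\smallskip
\textbf{Step 3.} We dominate $\tilde\rho$ by a limit of averages of off-diagonal joinings.

Use $(u,u',s,b)$ as coordinates on $\Omega$. The conditions defining $\Omega$ involve only $(u,u',s)$. For fixed $(u,u',s)$, the coordinate $b$ ranges over the interval
\[
\big[0,f^{(h)}(u)\big)\cap\big[-s,f^{(h)}(u')-s\big),
\]
whose length is at least $\frac12h\inf f$ for large $n$. The diagonal flow translates $b$ and fixes the other coordinates. By invariance,
\[
\rho|_\Omega=d\omega(u,u',s)\,db
\]
for a measure $\omega$ of total mass at most $2/(h\inf f)$.

Fix $(u,u',s)$. On the set where $r<f(T^i\tilde u)$, the map $(b,\tilde u)\mapsto\tilde z=(T^i\tilde u,r)$ is injective, since the levels of the tower are disjoint. It is also piecewise a translation. So it sends $db\,d\tilde u$ to a measure which is at most $m\mu$. Therefore the law of $(\tilde z,\ph_s\tilde z)$ considered in Step 2 is at most
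\[
\frac m{|U|}\int\mu_s\,d\omega(u,u',s)=\int\mu_s\,dP_n(s),
\]
where the total mass of $P_n$ is at most $2m/(h|U|\inf f)$. These masses are bounded. After passing to a further subsequence, Corollary~\ref{cor:dom} shows that $\rho$ is the product measure or is off-diagonal. This is a contradiction.
\end{proof}

\section{Interval exchange transformations}\label{sec:iets}

Recall the standard description of first return maps (see \cite{Ka} or \cite[Ch.~5]{CFS}). Let $J\subset I$ be an open interval. Remove from $J$ the points whose orbits hit an interior point of $D$ before returning to $J$, or hit an endpoint of $J$ before returning. At most $d+1$ points are removed, and at most $d+2$ open intervals remain. We call them the \emph{return intervals} of $J$. Each of them is the base of a tower whose height is its first return time to $J$, and is translated into $J$ at that time. By ergodicity, these towers fill $I$ up to a null set and the translations are non-zero.

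\begin{proposition}\label{prop:frames}
Every ergodic IET with $d$ intervals has a regular sequence of frames of area at least $1/(8(d+2)^6)$.
\end{proposition}

\begin{proof}
Put $p=d+2$. Inducing on a very short interval and choosing the largest tower, we obtain the base $J$ of a tower of arbitrarily large height $h_0$ with $h_0|J|\ge1/p$. All return times to $J$ are at least $h_0$. Let $J_1$ be the longest return interval of $J$, with return time $q_1$ and translation $\eta_1\ne0$. Then
\begin{equation}\label{eq:first}
|J_1|\ge\frac{|J|}p,\qquad \frac1{p^2}\le h_0|J_1|\le q_1|J_1|\le1,\qquad |\eta_1|<|J|.
\end{equation}
We distinguish two cases. In each of them we build a frame with $h\ge h_0$ and with all bounds depending only on $p$.

\smallskip
\textbf{Case 1:} $|\eta_1|\ge|J_1|/4$. Let $M=8p^3$. After removing at most $M(d+1)$ points, $J_1$ splits into at most $Mp$ open intervals, on each of which the first $M$ returns to $J$ follow one sequence of return intervals. Let $U$ be the longest of them. Let $q_2$ and $\eta_2$ be the time and the translation of its $M$-th return, and put $h=h_0$.

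Conditions (a)--(c) hold, because $U$, $U+\eta_1$ and $U+\eta_2$ are contained in $J$. We have
\[
h|U|\ge\frac{h|J_1|}{Mp}\ge\frac1{8p^6}.
\]
Each of the $M$ successive return times lies between $h$ and $1/|U|$, so $Mh\le q_2\le M/|U|$. Also $q_1\le p^2h$ and $h|\eta_j|\le h|J|\le1$. Finally, by \eqref{eq:first},
\[
|q_1\eta_2-q_2\eta_1|\ge\frac{Mh|J_1|}4-q_1|J|\ge\frac M{4p^2}-p=p.
\]

\smallskip
\textbf{Case 2:} $|\eta_1|<|J_1|/4$. Assume that $\eta_1>0$; the other sign is symmetric. Let $x_0$ be the left endpoint of $J_1$, and put
\[
K=\lfloor|J_1|/\eta_1\rfloor\ge4,\qquad h=(K-1)q_1,\qquad J'=(x_0,x_0+\eta_1).
\]
The translates of $(x_0,x_0+2\eta_1)$ by $j\eta_1$, $0\le j\le K-2$, lie in $J_1$. Hence this interval is $h$-free. The corresponding translates of $J'$ are disjoint, so $J'$ is the base of a tower of height $h$. Moreover
\[
1\ge h\eta_1\ge\frac{K-1}{K+1}\,q_1|J_1|\ge\frac3{5p^2}.
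\]
Let $U$ be the longest return interval of $J'$, with return time $q_2$ and translation $\eta_2$. Conditions (a)--(c) hold, because $U$, $U+\eta_1$ and $U+\eta_2$ are contained in $(x_0,x_0+2\eta_1)$ and $U\subset J'\subset J_1$. We have
\[
h|U|\ge\frac3{5p^3},\qquad 3q_1\le h\le q_2\le\frac1{|U|},\qquad|\eta_2|<\eta_1.
\]
Therefore
\[
|q_1\eta_2-q_2\eta_1|\ge(q_2-q_1)\eta_1\ge\frac23h\eta_1\ge\frac2{5p^2}.
\]

\smallskip
It remains to let $h_0\to\infty$ and pass to a subsequence along which $h|U|$ converges.
\end{proof}

\section{Joinings of von Neumann flows}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. Fix a regular sequence of frames of area $a$, with boxes $Q_n$. By Proposition~\ref{prop:frames} we may take $1/a\le8(d+2)^6$.

\begin{lemma}\label{lem:count}
Let $\rho$ be any joining of $T^f$ with a flow on $(Y,\nu)$. Let $\beta$ be the weight of $\mu\otimes\mu$ in the ergodic decomposition of $\widehat\rho$. Then
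\[
\widehat\rho(\Orb)\ge a(1-\beta).
\]
\end{lemma}

\begin{proof}
Put $\gamma=\widehat\rho(\Orb)$. By the Cauchy--Schwarz inequality,
\[
\widehat\rho(Q_n\times Q_n)=\int\rho_y(Q_n)^2\,d\nu(y)\ge\mu(Q_n)^2.
\]
The off-diagonal components of $\widehat\rho$ have total weight $\gamma$, and each gives $Q_n\times Q_n$ measure at most $\mu(Q_n)$. The product component contributes $\beta\mu(Q_n)^2$. By Theorem~\ref{thm:key} and dominated convergence, the contribution of all other components tends to zero. In the limit, $a^2\le\gamma a+\beta a^2$.
\end{proof}

\begin{proposition}\label{prop:fej}
Let $\rho$ be a non-product ergodic joining of $T^f$ with an ergodic flow on $Y$. Then almost every $\rho_y$ is uniformly distributed on a finite set of points lying on distinct orbits.
\end{proposition}

\begin{proof}
If $\widehat\rho=\mu\otimes\mu$, then $\rho_y(A)$ has variance zero for every $A$, and $\rho$ is the product measure. Hence $\beta<1$, and Lemmas~\ref{lem:count} and~\ref{lem:atoms} apply.
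\end{proof}

In particular, every non-product ergodic self-joining of $T^f$ is finite. Call two of them \emph{equivalent} if one is a time shift $\rho^\tau$ of the other.

\begin{proposition}\label{prop:core}
The flow $T^f$ has a factor $X_0$ with $N$-point fibres, $N\le1/a$, for which assertion (i) of Theorem~\ref{thm:main} holds. This factor has minimal self-joinings.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $\rho_1,\dots,\rho_l$ be pairwise inequivalent non-product ergodic self-joinings. Given the first coordinate $z$, the conditional measure of $\rho_i$ is uniform on a set $F_i(z)$ of $k_i$ points lying on distinct orbits. We choose versions which satisfy $F_i(\ph_tz)=\ph_tF_i(z)$ for all $t$, on an invariant set of full measure.

Suppose that $F_i(z)$ and $F_j(z)$ meet a common orbit for a set of $z$ of positive measure. The number $\tau$ with $\ph_\tau w\in F_j(z)$ is an invariant function of $(z,w)$, so it is defined and constant $\rho_i$-almost everywhere. Then $\rho_i^\tau\ll\rho_j$. By ergodicity $\rho_i^\tau=\rho_j$, and so $i=j$.

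Hence $F(z)=\bigcup_iF_i(z)$ consists of $N=\sum_ik_i$ points lying on distinct orbits. The uniform measures on the sets $F(z)$ are the conditional measures of the finite joining $\sum_i(k_i/N)\rho_i$. Its relative square over the first coordinate is finite, so it has $\beta=0$. It gives $\Orb$ measure $1/N$. By Lemma~\ref{lem:count}, $N\le1/a$.

Consequently there are only finitely many equivalence classes. From now on $\rho_1,\dots,\rho_l$ represent all of them, including the class of off-diagonal joinings.

\smallskip
\textbf{Step 2.} We choose the representatives coherently. Let $O(z)$ be the set of the $N$ orbits which meet $F(z)$. It contains the orbit of $z$ and is constant along that orbit. Choose $w$ uniformly in $F(z)$ and $w'$ uniformly in $F(w)$. The law of $(z,w')$ is a finite self-joining, so its ergodic components are time shifts of the $\rho_i$. Therefore $O(w)\subset O(z)$ almost surely. As both sets have $N$ elements, $O(w)=O(z)$.

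For points with $O(z)=O(w)$, let $c(z,w)$ be the average, over the $N$ orbits in $O(z)$, of the signed time from the point of $F(z)$ to the point of $F(w)$ on that orbit. Then
\[
c(z,w)+c(w,w')=c(z,w'),\qquad c(\ph_sz,\ph_tw)=c(z,w)+t-s.
\]
Write $z\sim w$ if $O(z)=O(w)$ and $c(z,w)=0$. On an invariant set of full measure this is a flow-invariant equivalence relation, and the class of $z$ has exactly one point on each orbit of $O(z)$.

The function $c$ is invariant under the diagonal flow, so it equals a constant $c_i$ almost everywhere for $\rho_i$. Thus the class of $z$ is $\bigcup_i\ph_{-c_i}F_i(z)$. Averaging over classes is therefore the Markov operator of the joining
\begin{equation}\label{eq:rel}
\sum_i\frac{k_i}N\,\rho_i^{-c_i}.
\end{equation}
It preserves integrals, so it is the conditional expectation onto the functions that are constant on classes. Hence the quotient $X_0=X/\!\sim$ is a factor with $N$-point fibres, and \eqref{eq:rel} is the relatively independent joining over it. This proves (i).

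\smallskip
\textbf{Step 3.} Every ergodic self-joining of $X_0$ is the projection of an ergodic self-joining of $T^f$. The latter is the product measure or a time shift of some $\rho_i^{-c_i}$, and $\rho_i^{-c_i}$ projects onto the diagonal joining. So $X_0$ has minimal self-joinings.
\end{proof}

The flow on $X_0$ is weakly mixing and non-trivial, hence aperiodic. Its \emph{$k$-th symmetric power} is the factor of its $k$-th Cartesian power formed by unordered $k$-tuples. The next lemma is a standard consequence of minimal self-joinings, cf.\ \cite{dJR}.

\begin{lemma}\label{lem:msj}
Let $\rho$ be an ergodic joining of $X_0$ with a flow on $Y$, which is finite over $Y$. Then $\rho_y$ is uniform on $k$ points, and these points define a factor map from $Y$ onto the $k$-th symmetric power of $X_0$. If $\rho$ is also finite over $X_0$, then $k=1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:atoms}, $\rho_y$ is uniform on $k$ points lying on distinct orbits. Ordering them at random gives a $k$-fold self-joining of $X_0$. Its two-dimensional marginals give no mass to pairs on a common orbit, so they are product measures. By Theorem~\ref{thm:pid} the joining is the product measure, which proves the first claim. If $\rho$ is finite, then so are these marginals. This is impossible for $k\ge2$.
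\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Weak mixing, the existence of the core and (i) follow from Corollary~\ref{cor:wm} and Propositions~\ref{prop:frames} and~\ref{prop:core}.

(iii) A non-product ergodic joining of $T^f$ with $Y$ is finite over $Y$ by Proposition~\ref{prop:fej}. The same holds for its projection to $X_0\times Y$, so Lemma~\ref{lem:msj} applies. Conversely, a symmetric power of $X_0$ has a non-product joining with $X_0$, and this joining lifts to any extensions of the two flows.

(ii) If $Y$ is a non-trivial factor of $T^f$, the graph of the factor map is a non-product ergodic joining. By Proposition~\ref{prop:fej} it is finite, and so is its projection to $X_0\times Y$. By Lemma~\ref{lem:msj}, the $X_0$-coordinate is a function of the $Y$-coordinate.

(iv) A non-product ergodic joining of two von Neumann flows is finite, by Proposition~\ref{prop:fej} applied to each of them. So is its projection to the product of the cores. Applying Lemma~\ref{lem:msj} in both directions, we see that this projection is the graph of an isomorphism. Conversely, flows with a common non-trivial factor are not disjoint.
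\end{proof}

\begin{corollary}
Every von Neumann flow is mildly mixing, has at most $2^N$ non-trivial factors, and has index at most $N$ in its centralizer.
\end{corollary}

\begin{proof}
If a non-trivial factor were rigid, the diagonal joining of that factor would be the projection of a limit $J$ as in Theorem~\ref{thm:lip}. This is impossible, since the diagonal joining is singular to its non-zero time shifts. By (ii), the relatively independent joining over a non-trivial factor is a convex combination of some of the joinings $\rho_i^{-c_i}$. The set of those which occur determines the fibres of the factor. Finally, the graph of an element of the centralizer is a time shift of some $\rho_i$.
\end{proof}

\section{Rescalings and non-reversibility}\label{sec:resc}

The use of weak limits to exclude self-similarities goes back to \cite{FL09b}. Here the Lipschitz constant from Theorem~\ref{thm:lip} provides a numerical invariant of the core.

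\begin{proof}[Proof of Theorem~\ref{thm:resc}]
We may assume that $c'=1$. Joinings of $(\ph_{ct})$ with a flow $(\psi_t)$ are the same as joinings of $(\ph_t)$ with $(\psi_{t/c})$. So the results of Section~\ref{sec:main} hold for $(\ph_{ct})$, with the rescaled core. If $(\ph_t)$ and $(\ph_{ct})$ are not disjoint, the proof of Theorem~\ref{thm:main}(iv) gives an automorphism $\Psi$ of $X_0$ such that
\[
\Psi\ph_t=\ph_{ct}\Psi\qquad(t\in\re).
\]

(i) Let $\mathcal L$ be the set of limits of off-diagonal joinings of $X_0$ along times tending to $\pm\infty$, and put
\[
\kappa=\sup\Big\{\frac{|J^\tau(A)-J(A)|}{|\tau|}:\ J\in\mathcal L,\ \tau\ne0,\ A\subset X_0\times X_0\text{ Borel}\Big\}.
\]
Every $J\in\mathcal L$ is the projection of a limit of the same kind for $T^f$. Hence $\kappa<\infty$ by Theorem~\ref{thm:lip}. If $\kappa=0$, then every $J\in\mathcal L$ is the product measure, so $X_0$ is mixing. This contradicts Theorem~\ref{thm:nomix}. Thus $0<\kappa<\infty$.

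The map $\Psi\times\Psi$ permutes $\mathcal L$ and turns the time shift by $\tau$ into the time shift by $c\tau$. It follows that $\kappa=|c|\kappa$, and so $|c|=1$.

(ii) Let $c=-1$. Then $\Psi^2$ commutes with the flow, so $\Psi^2=\ph_s$ for some $s$, by minimality of self-joinings. Since $\Psi$ commutes with $\Psi^2$, we get $\ph_s=\ph_{-s}$, and $s=0$. Thus $\Psi$ is an involution. That both cases occur is shown by Example~\ref{ex:AY} and Proposition~\ref{prop:inv} below.
\end{proof}

\begin{example}\label{ex:AY}
Let $\alpha+\alpha^2+\alpha^3=1$ with $\alpha>0$, and cut $I$ into three intervals of lengths $\alpha,\alpha^2,\alpha^3$. Let $\sigma_2$ exchange the two halves of each of them, and let $\sigma_1$ be the rotation by $1/2$. Then $T=\sigma_1\sigma_2$ is the Arnoux--Yoccoz IET \cite{AY}, which is uniquely ergodic. The roof $f(x)=1+x+\sigma_2(x)$ satisfies $S(f)=2$ and $f\circ\sigma_2=f$. Since $T\sigma_2T=\sigma_2$, the involution $(x,r)\mapsto(\sigma_2x,f(x)-r)$ respects the identification of $(x,f(x))$ with $(Tx,0)$. It conjugates $T^f$ to its inverse.
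\end{example}

The next criterion rests on the asymmetry detected in \cite{FKL,BF,BFR}: the return time of a point drifts in opposite directions under the flow and under its inverse.

\begin{proposition}\label{prop:inv}
Suppose that there are $q_n\in\n$, non-zero numbers $\eta_n\to0$ and sets $W_n\subset I$ such that
\[
\liminf\Leb(W_n)>\tfrac34,\qquad\Leb(W_n\triangle TW_n)\to0,\qquad T^{q_n}x=x+\eta_n\ \text{ on }W_n,
\]
and the oscillations of $f^{(q_n)}$ on $W_n$ are bounded. Then $T^f$ is disjoint from its inverse. In particular, this holds for every von Neumann flow over an irrational rotation.
\end{proposition}

\begin{proof}
Suppose that $\rho$ is a non-product ergodic joining of $(\ph_t)$ and $(\ph_{-t})$. We suppress the index $n$, and write $F=f^{(q)}$ and $\bar y=T^{-q}y$. Let $E=\{x\in W,\ \bar y\in W\}$. By Remark~\ref{rem:almost}, applied to $W$ and $T^qW$, we have $\rho(E)\ge\frac12+b$ for some $b>0$ and all large $n$. On $E$ we have $\bar y=y-\eta$, and the function
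\[
\Theta=-f^{(q)}(x)-f^{(-q)}(y)=F(\bar y)-F(x)
\]
is bounded. By Lemma~\ref{lem:return}, $\Theta\to0$ in probability on $E$.

Fix $\ep>0$ and put $t=\ep m/|\eta|$. With probability at least $2b$, both $(z,w)$ and $(z_1,w_1)=(\ph_tz,\ph_{-t}w)$ belong to $E$. The base points satisfy $x_1=T^kx$ and $y=T^ly_1$, where $k|\eta|$ and $l|\eta|$ tend to $\ep$ in probability. Apply \eqref{eq:comm}, and then \eqref{eq:split} and Lemma~\ref{lem:shear} with the parameter $\lceil2\ep/|\eta|\rceil$. Outside a set of probability $O(\ep)+o(1)$ we obtain
\begin{align*}
F(x_1)-F(x)&=f^{(k)}(x+\eta)-f^{(k)}(x)=k\eta S+o(1),\\
F(\bar y)-F(\bar y_1)&=f^{(l)}(y_1)-f^{(l)}(y_1-\eta)=l\eta S+o(1).
\end{align*}
Adding these equalities gives $|\Theta(z,w)-\Theta(z_1,w_1)|=2\ep|S|+o(1)$. If $\ep$ is small compared with $b$, this happens with probability at least $b$ while both pairs are in $E$. This contradicts $\Theta\to0$ and the invariance of $\rho$.

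For the rotation by $\alpha$ with convergents $p_n/q_n$, take $\eta_n=q_n\alpha-p_n$ and $W_n=\{x\in I:x+\eta_n\in I\}$. The oscillations are bounded by the Denjoy--Koksma inequality.
\end{proof}

\section{Typical interval exchange transformations}\label{sec:typ}

In this section $\pi$ is an irreducible permutation of $d\ge2$ symbols, $\Lambda^d$ is the simplex of length vectors, and $D$ consists of the endpoints of the intervals exchanged by $T=T_{\pi,\la}$. For almost every $\la$ the map $T$ is ergodic and its Rauzy--Veech induction is defined for all times \cite{Ve}.

A step of the induction yields an interval $[0,\ell)$, on which the first return map of $T$ exchanges $d$ intervals $I'_j$ according to a permutation $\pi'$. Their lengths are $\ell\la'_j$ with $\la'\in\Lambda^d$. The interior of $I_j'$ is the base of a tower whose height $s_j$ is its return time, and $\ell\sum_js_j\la_j'=1$.

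We use the following fact, as in Sections 7 and 8 of \cite{BF}. There are a permutation $\pi_0$ with $\pi_0(1)=d$, $\pi_0(d)=1$ and a constant $C_0$ such that, for every non-empty open $\mathcal V\subset\Lambda^d$ and almost every $\la$, infinitely many steps of the induction satisfy
\begin{equation}\label{eq:RV}
\pi'=\pi_0,\qquad\la'\in\mathcal V,\qquad s_i\le C_0s_j\quad\text{for all }i,j.
\end{equation}
To see this, choose such a $\pi_0$ in the Rauzy class of $\pi$ \cite{Rau}, and a loop of the induction at $\pi_0$ with a positive matrix $B$. By Veech's recurrence and ergodicity theorem \cite{Ve}, almost every orbit visits infinitely often the open set of data with permutation $\pi_0$ and lengths proportional to a vector in $B\mathcal V$. After each visit it follows the loop and arrives in $\{\pi_0\}\times\mathcal V$. The ratios of the heights are then bounded by the largest ratio of entries of $B$.

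\begin{proof}[Proof of Theorem~\ref{thm:typ}]
Fix an integer $K\ge3$ so large that
\[
0.98\cdot\frac{K-1}{K+1}\cdot\Big(1+\frac{2C_0}K\Big)^{-1}\ge0.9.
\]
Let $\mathcal V$ consist of the vectors of $\Lambda^d$ which are sufficiently close to $(\frac1{K+1},0,\dots,0,\frac K{K+1})$. Consider a step satisfying \eqref{eq:RV}, and put $\alpha=\ell/(K+1)$. The first return map translates $I_d'$ by $\eta_1=-\ell(1-\la_d')$, which is close to $-\alpha$. It translates $I'_1$ by $\ell(1-\la_1')$, which is close to $K\alpha$. Put
\begin{gather*}
U=(\ell-0.99\alpha,\ \ell-0.01\alpha),\qquad\widetilde U=(\ell-0.995\alpha,\ \ell-0.005\alpha),\\
h=(K-1)s_d,\qquad q_1=s_d,\qquad q_2=Ks_d+s_1,\qquad\eta_2=K\eta_1+\ell(1-\la_1').
\end{gather*}
If $\mathcal V$ is small enough, then:
\begin{itemize}
\item the intervals $\widetilde U+j\eta_1$, $0\le j<K$, are disjoint and lie in the interior of $I_d'$;
\item the interval $\widetilde U+K\eta_1$ lies in the interior of $I_1'$;
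\item $|\eta_2|<0.005\alpha$, $|\eta_1|<2\alpha$ and $1-\la_d'<2/K$.
\end{itemize}
These data form a frame. Conditions (a) and (b) follow from the first two properties. For (c), the convex hull of $U\cup(U+\eta_1)$ stays in the interior of $I_d'$ under the translations by $j\eta_1$, $0\le j\le K-2$, and the convex hull of $U\cup(U+\eta_2)$ lies in $\widetilde U$.

Since $1=\ell\sum_js_j\la_j'\le\ell s_d(1+2C_0/K)$, we have $h|U|\ge0.9$. The numbers $q_j/h$ and $h|\eta_j|$ are bounded. Also
\[
|q_1\eta_2-q_2\eta_1|\ge h|\eta_1|-h|\eta_2|\ge\tfrac12.
\]
So for almost every $\la$ we obtain a regular sequence of frames of area $a\ge0.9$.

(ii) If $f$ is absolutely continuous on the exchanged intervals, these are frames for $T^f$. Proposition~\ref{prop:core} gives $N\le1/a<2$. Hence $T^f$ coincides with its core.

(i) Let $f$ be any von Neumann roof over $T$, and put $W=\bigcup_{0\le i<h}T^iU$. Then $\Leb(W)\ge0.9$, $\Leb(W\triangle TW)\le2|U|\to0$, and $T^{q_1}x=x+\eta_1$ on $W$. For $x\in W$, the points $x,Tx,\dots,T^{q_1-1}x$ lie one in each level of the tower over $I_d'$. So the oscillation of $f^{(q_1)}$ on $W$ is at most the total variation of $f$, wherever the discontinuities of $f$ are. Proposition~\ref{prop:inv} applies. It also covers the case of irrational rotations.
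\end{proof}

\end{document}
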